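\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{Wick Rotation of Renormalized Feynman Amplitudes on Smooth Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that Wick rotation is valid to all orders of renormalized perturbation theory for a massive scalar field, on spacetimes which need be neither analytic nor stationary and whose Cauchy surface may be non-compact. The zeta-renormalized Euclidean amplitude of every Feynman graph is holomorphic in the complex metric and has a smooth boundary value at Lorentzian metrics which vary slowly at large times. The boundary value of the Green function is the Feynman propagator, and those of the amplitudes solve the Epstein--Glaser renormalization problem. The resulting prescription is local, and so extends to all globally hyperbolic spacetimes. This answers a question of Dang and Zhang.
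\end{abstract}

\tableofcontents

\section{Introduction}

Perturbative quantum field theory is usually computed in Euclidean signature, where the field operator is elliptic, and the answer is then continued to real time. On Minkowski space this is justified by holomorphy in the time variable. A spacetime whose metric is merely smooth has no complex time, and the Euclidean and Lorentzian perturbation theories on manifolds were accordingly built by separate methods. What can still be complexified is the metric. In terms of a lapse $\mathsf N$ and a shift $\beta$, the simplest deformation is
\begin{equation}\label{eq:lapse}
g_w=w^2\mathsf N^2dt^2+h_t(dx+\beta\,dt,\,dx+\beta\,dt),\qquad \Re w>0 .
\end{equation}
It is Riemannian for $w>0$ and becomes Lorentzian as $w\to i$.

S. Amar \cite{Am} recently showed that the index of a Dirac operator is constant along this deformation, on asymptotically ultra-static spacetimes with compact Cauchy surface. He put forward a theory of Feynman propagators and Wick rotation for non-compact Cauchy surfaces as a further goal. Here we ask whether the quantum field theory itself survives the limit $w\to i$. The difficulty is that a Feynman amplitude is a product of Green functions which must be renormalized where points collide. In the limit every factor also becomes singular along light cones, and these run into the collision set. We show that the renormalized amplitudes nevertheless converge, and we identify their limits.

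The results are described in subsection \ref{sub:summary} and compared with the literature in subsection \ref{sub:previous}. Section \ref{sec:boundary} proves a general theorem on Lorentzian boundary values, section \ref{sec:complex} checks its hypotheses for Feynman amplitudes, and section \ref{sec:wick} carries out the Wick rotation.

\subsection{Summary of Results}\label{sub:summary}

We work on $M=\R_t\times\Sigma$, where $\Sigma$ is any manifold of bounded geometry. Apart from uniform bounds, we ask of the Lorentzian metric $g_0$ that $dt$ be timelike, that $\partial_t$ be timelike for large $|t|$, and that $t\partial_tg_0\to0$. There is no smallness condition at finite times. The complex metrics we use are the allowable metrics of Kontsevich and Segal \cite{KS}, which include \eqref{eq:lapse}. The field has a mass $m>0$.

\begin{theorem}[Informal; see theorems \ref{thm:propagator} and \ref{thm:main}]
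Let $\Gamma$ be any Feynman graph, in any dimension $n\geq2$, possibly with derivative couplings. Its zeta-renormalized Euclidean amplitude $R_\Gamma(g)$ is a holomorphic function of the allowable metric $g$, and:
\begin{itemize}
\item As $g\to g_0$ in an arbitrary way from the Feynman side, $R_\Gamma(g)$ converges together with all its derivatives in $g$.
\item The Green function converges to a Feynman propagator $G$ of $g_0$. This is an exact fundamental solution and satisfies the Feynman condition at $t=\pm\infty$.
\item The limits $R_\Gamma(g_0)$ renormalize the products of $G$. They satisfy the Epstein--Glaser factorization identities, the power counting bound and a microlocal spectrum condition.
\end{itemize}
\end{theorem}

The conditions at infinity only serve to select a propagator. We show in subsection \ref{sub:local} that the prescription depends locally on the metric, so that it defines renormalized amplitudes on every smooth globally hyperbolic spacetime.

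The limits are obtained without a Hadamard parametrix or hyperbolic estimates. They come from the following principle, which is not specific to perturbation theory.

\begin{theorem}[Informal; see theorem \ref{thm:boundary} and proposition \ref{prop:WF}]
Let $u(g)$ be a distribution on a power of $M$ which depends holomorphically on the allowable metric $g$ and is covariant under diffeomorphisms. If it grows at most polynomially near the boundary of the allowable domain, then it has a smooth boundary value at $g_0$. The wavefront set of the boundary value satisfies a Feynman condition.
\end{theorem}

The reason is that there is a vector field $X$ for which $-iL_Xg_0$ points strictly into the allowable domain. If $X$ had a complex flow, covariance would let us move $g_0$ to the interior without changing anything. We use a Taylor polynomial of the flow instead. Its error is $O(s^J)$ at distance $s$ from the boundary, and for large $J$ this beats polynomial growth.

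All amplitudes are paired with compactly supported test functions, so we take no adiabatic limit. We also do not examine further normalization conditions which one may impose on time-ordered products, such as unitarity.

\subsection{Comparison with Previous Work}\label{sub:previous}

On Minkowski space the passage between the two signatures in perturbation theory is classical; see Zimmermann \cite{Zi} and Speer \cite{Sp}. On static spacetimes one can still continue in $t$ \cite{JR}. On analytic spacetimes, G\'erard and Wrochna \cite{GW,Wr} relate two-point functions to Euclidean Green functions. Rotating the metric rather than the time goes back to Candelas and Raine \cite{CR}, and \eqref{eq:lapse} is studied by Banerjee and Niedermaier \cite{BN}. Estimates which are uniform under a Wick rotation were proved by Gell-Redman, Haber and Vasy \cite{GHV} in their study of perturbations of Minkowski space, and by Amar \cite{Am}. These estimates concern linear operators and do not involve renormalization. They cover massless fields, and in \cite{Am} vector bundles, which we do not. On the other hand, the Wick rotation in \cite{Am} requires a compact Cauchy surface and exponential convergence to ultra-static metrics.

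Kontsevich and Segal \cite{KS} take holomorphy in the metric as an axiom. They obtain Lorentzian limits on real-analytic globally hyperbolic spacetimes by moving the spacetime inside its complexification. Wedeen \cite{We} removes analyticity for theories which depend only on the volume form. Our section \ref{sec:boundary} combines the idea of Kontsevich and Segal with a device from scattering theory: replacing a complex flow by its Taylor polynomial and integrating a differential inequality is the method of Mourre \cite{Mo} and of Jensen, Mourre and Perry \cite{JMP}. They apply it to a resolvent, and we apply it to nonlinear functions of the metric.

Lorentzian renormalization on curved spacetimes is due to Brunetti and Fredenhagen \cite{BF} and, in locally covariant form, to Hollands and Wald \cite{HW}. Both follow Epstein and Glaser \cite{EG}. The existence of Lorentzian renormalized amplitudes is therefore known, and what is new here is that they are boundary values of Euclidean ones. Lorentzian analytic regularizations based on the Hadamard parametrix appear in \cite{Da,GHP}, and complex powers of the wave operator on scattering spaces in \cite{DW}.

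On the Euclidean side, the closest work is that of Dang and Zhang \cite{DZ}. They renormalize all graphs on a closed Riemannian manifold by placing a complex power of the Laplacian on each edge. We use their regularization, and section \ref{sec:complex} extends their meromorphic continuation theorem to complex metrics, with polynomial bounds. In their introduction they ask for a covariant regularization of this kind on smooth Lorentzian spacetimes which are not geodesically convex. They also ask whether one can renormalize in Euclidean signature and then Wick rotate. Theorem \ref{thm:main} does both.

\subsection{Notation}

\begin{itemize}
\item $(\Sigma,h)$ is a connected complete Riemannian manifold of dimension $n-1\geq1$, with positive injectivity radius and with curvature bounded together with all its derivatives. Norms, determinants and Sobolev spaces on $M=\R\times\Sigma$ refer to $dt^2+h$. We write $C_b^\infty$ for tensors which are bounded with all derivatives. Lorentzian metrics have signature $(-,+,\dots,+)$.
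\item $\cS$ is the Fr\'echet space of complex symmetric $2$-tensors $g$ with $\langle t\rangle^j\partial_t^jg\in C_b^\infty$ for all $j\geq0$.
\item For a finite set $\cV$, distributions on $M^\cV$ may carry tensor indices at each point $x_v$. Test functions are then compactly supported smooth tensor densities of the dual type. Diffeomorphisms and vector fields of $M$ act diagonally on $M^\cV$. For $(x,\xi)\in T^*M^\cV$ we write $\xi(X)=\sum_v\xi_v(X(x_v))$.
\item For a closed cone $\Lambda$, $u_j\to u$ in $\cD'_\Lambda$ means that $u_j\to u$ weakly and that the localized Fourier transforms of $u_j$ decay rapidly away from $\Lambda$, uniformly in $j$. Tensor products, pullbacks by projections and proper pushforwards are sequentially continuous in this sense. So is the product
\[
\cD'_{\Lambda_1}\times\cD'_{\Lambda_2}\to\cD'_{\Lambda_1\cup\Lambda_2\cup(\Lambda_1+\Lambda_2)},
\]
which is defined when $\Lambda_1+\Lambda_2$ contains no zero covector. See \cite[section 8.2]{Ho} and \cite{BDH}. Products of distributions are always meant in this sense.
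\end{itemize}

\section{Lorentzian Boundary Values}\label{sec:boundary}

We first construct the vector fields which push a Lorentzian metric into the complex domain. We then use them to take boundary values and to estimate wavefront sets.

\subsection{Allowable Metrics and Escape Fields}

\begin{definition}\label{def:admissible}
A Lorentzian metric $g_0\in\cS$ with bounded inverse is admissible if, for some $c>0$:
\begin{itemize}
\item $g_0^{-1}(dt,dt)\leq-c$;
\item there is a vector field $V\in C_b^\infty$ with $Vt=1$ and $g_0(V,V)\leq-c$, equal to $\partial_t$ for large $|t|$;
\item $\sup_\Sigma|t\partial_tg_0|\to0$ as $|t|\to\infty$.
\end{itemize}
\end{definition}

Causal vectors then satisfy $|v|\leq C|dt(v)|$, so the level sets of $t$ are Cauchy surfaces. Admissible metrics form an open subset of the closed real subspace of $\cS$ defined by the last condition, and smooth dependence on $g_0$ will refer to this space. For compact $\Sigma$ they include the exponentially decaying perturbations of stationary metrics with timelike Killing field considered in \cite{Am}.

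\begin{definition}[{after \cite[Definition 2.1]{KS}}]
Let $g$ be a non-degenerate complex symmetric $2$-tensor and $\mu$ a continuous square root of $\det g$. Let $Q(g)$ be $\mu$ times the bilinear form induced by $g^{-1}$ on the real exterior algebra of $T^*M$. Let $\kappa(g)$ be the infimum over $M$ of the least eigenvalue of $\Re Q(g)$. We call $g$ allowable, and write $g\in\cA$, if $g\in C_b^\infty$, $g^{-1}$ is bounded, and $\kappa(g)>0$ for a choice of $\mu$. In that case we set
\[
[g]_k=2+\|g\|_{C^k}+\|g^{-1}\|_{C^0}+\kappa(g)^{-1}.
\]
\end{definition}

In degrees $0$ and $1$ the condition says
\begin{equation}\label{eq:coercive}
\Re\mu\geq\kappa,\qquad \Re\big(\mu\,g^{-1}(\xi,\bar\xi)\big)\geq\kappa|\xi|^2 .
\end{equation}
In particular it determines $\mu$. Since $Q$ is polynomial in $\mu$ and $g^{-1}$, there is an $N$ such that the $C^k$-ball of radius $[g]_k^{-N}$ about $g$ lies in $\cA$, and $[\,\cdot\,]_k\leq3[g]_k$ on this ball.

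Near an admissible $g_0$ we always use the branch of $\mu$ which is close to $i|\det g_0|^{1/2}$. Then $Q$ is holomorphic near $g_0$ and purely imaginary on real metrics. We say that $g\to g_0$ \emph{from the Feynman side} if $g\to g_0$ in $\cS$ and $g$ is allowable for this branch.

\medskip
\noindent\textbf{Example:} Let $\mathsf N^{-2}=-g_0^{-1}(dt,dt)$, and let $\nu$ be a one-form with $g_0^{-1}(\nu,\nu)=-1$ which equals $\mathsf N\,dt$ outside a compact set. Set
\begin{equation}\label{eq:gw}
g_w=g_0+(1+w^2)\,\nu\otimes\nu .
\end{equation}
In a suitable frame $g_w=\operatorname{diag}(w^2,1,\dots,1)$, and $Q(g_w)$ is diagonal with entries which are positive multiples of $w$ and $w^{-1}$. So $g_w\in\cA$ for $\Re w>0$, and $g_w\to g_0$ from the Feynman side as $w\to i$. The choice $\nu=\mathsf N\,dt$ gives \eqref{eq:lapse}.
\medskip

Let $\cX$ be the space of real vector fields which are $C_b^\infty$ on each slab $|t|\leq T$ and have the form $(a_\pm t+b_\pm)\partial_t$ for large $\pm t$. For $X\in\cX$, the Lie derivative $L_X$ is continuous on $\cS$. The flow $\Phi_r$ of $X$ is affine in $t$ at the two ends, so $\Phi_r^*$ is bounded on each $C^k$ and $H^k$, uniformly for $|r|\leq1$.

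\begin{definition}
We call $X\in\cX$ an escape field for $g_0$ if $\Re\,dQ_{g_0}(-iL_Xg_0)$ is uniformly positive definite on $M$.
\end{definition}

Escape fields form a convex cone, which is stable under compactly supported $C^1$-small perturbations.

\begin{lemma}\label{lem:escape}
Let $g_0$ be admissible and $a\in\R$. There is an escape field $X=f(t)V$ with $f'\geq1$ and $f(a)=0$.
\end{lemma}
\textbf{Proof:} Let $g^\zeta$ be the pullback of $g_0$ by the linear map which multiplies $V$ by $\zeta\in\mathbb C$ and fixes $\ker dt$. Then
\[
L_{fV}g_0=f'\,\partial_\zeta g^\zeta|_{\zeta=1}+f\,L_Vg_0 .
\]
Write a real form as $\alpha=\alpha_0+dt\wedge\alpha_1$ with $\iota_V\alpha_0=\iota_V\alpha_1=0$. If $(\cdot,\cdot)$ is the pairing induced by $g_0^{-1}$, then
\[
Q(g^\zeta)(\alpha,\alpha)=i|\mu|\Big(\zeta(\alpha_0,\alpha_0)+2(\alpha_0,dt\wedge\alpha_1)+\zeta^{-1}(dt\wedge\alpha_1,dt\wedge\alpha_1)\Big),
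\]
where $|\mu|=|\det g_0|^{1/2}$. Applying $-i\partial_\zeta$ at $\zeta=1$ gives
\[
|\mu|\big((\alpha_0,\alpha_0)-(dt\wedge\alpha_1,dt\wedge\alpha_1)\big).
\]
The annihilator of the timelike vector $V$ is spacelike, and the pairing is negative definite on multiples of the timelike covector $dt$. So this expression is at least $c|\alpha|^2$, uniformly on $M$ by the bounds of definition \ref{def:admissible}. With $q(t)=\sup_\Sigma|L_Vg_0|$ we obtain
\[
\Re\,dQ_{g_0}(-iL_{fV}g_0)\geq cf'-C|f|q .
\]

The function $q$ is bounded and $tq\to0$. Choose $T$ so that $C|t-a|q\leq c/2$ for $|t-a|\geq T$, and choose $B\geq1$ with $C\sup q\leq cB/2$. Let $f=\sinh(B(t-a))$ for $|t-a|\leq T$. Extend $f$ so that it is odd about $a$, convex for $t\geq a$, and affine for large $t$. Then $f'\geq1$. We have $|f|\leq f'/B$ for $|t-a|\leq T$, and $|f|\leq|t-a|f'$ everywhere by convexity. Hence $cf'-C|f|q\geq c/2$. $\Box$

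\subsection{Boundary Values of Covariant Families}

\begin{definition}
Let $u(g)$, $g\in\cA$, be a family of distributions on $M^\cV$. It is tempered if $u(g)(\varphi)$ is holomorphic along complex lines in $\cA$, and if for each compact $K\subset M^\cV$ there are $C,k,N$ with
\[
|u(g)(\varphi)|\leq C[g]_k^N\|\varphi\|_{C^k},\qquad\supp\varphi\subset K .
\]
It is covariant if $u(\Phi_r^*g)(\Phi_r^*\varphi)=u(g)(\varphi)$ for the flow of every $X\in\cX$.
\end{definition}

Cauchy's estimates on the balls described after \eqref{eq:coercive} show that a tempered family is analytic for the $C^k$ norm. They also give exponents $N_0\leq N_1\leq\cdots$ such that
\begin{equation}\label{eq:cauchy}
|d^ju(g)(\dot g_1,\dots,\dot g_j)(\varphi)|\leq C_j[g]_k^{N_j}\|\varphi\|_{C^k}\prod_l\|\dot g_l\|_{C^k}.
\end{equation}
For $g\in\cA\cap\cS$ we have $L_X^2g\in C_b^\infty$, so Taylor's formula gives $\Phi_r^*g=g+rL_Xg+O(r^2)$ in $C^k$. A tempered covariant family therefore satisfies the Ward identity
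\begin{equation}\label{eq:ward}
du(g)(L_Xg)(\varphi)+u(g)(L_X\varphi)=0 .
\end{equation}

\begin{theorem}\label{thm:boundary}
Let $u$ be tempered and covariant, and let $g_0$ be admissible. As $g\to g_0$ from the Feynman side, $u(g)$ converges to a distribution $u(g_0)$, and all derivatives of $u$ in directions belonging to $\cS$ converge as well. The boundary value $u(g_0)(\varphi)$ depends smoothly on $g_0$.
\end{theorem}
\textbf{Proof:} Fix a compact set $K$, with $k$ and $N_j$ as in \eqref{eq:cauchy}. Fix an escape field $X$ and an integer $J\geq1$, and set
\begin{equation}\label{eq:T}
T_s=\sum_{j=0}^J\frac{(-isL_X)^j}{j!},\qquad D=-\frac{(-iL_X)^{J+1}}{J!},\qquad\text{so that}\quad(\partial_s+iL_X)T_s=s^JD .
\end{equation}

1) We show that $g_s=T_sg$ moves into $\cA$ at a linear rate. Let $\cU$ be a small neighborhood of $g_0$ in $\cS$, on which $L_X^jg$ is bounded in $C^k$ for $j\leq J+1$. Let $\cU^+$ be the set of $g\in\cU$ with $\Re Q(g)\geq0$. It contains all real $g\in\cU$ and all $g\in\cU$ on the Feynman side. For $g\in\cU^+$ we have, uniformly on $M$,
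\[
\Re Q(g_s)=\Re Q(g)+s\Re\,dQ_g(-iL_Xg)+O(s^2)\geq cs-Cs^2 .
\]
So there is an $s_0>0$ such that
\begin{equation}\label{eq:margin}
g_s\in\cA\cap\cS,\qquad[g_s]_k\leq C/s\qquad\text{for }g\in\cU^+,\ 0<s\leq s_0 .
\end{equation}

2) Let $g\in\cU^+$ be allowable, and let $\varphi_s$ be any smooth family of test functions. We differentiate $u(g_s)(\varphi_s)$ in $s$ and add $i$ times \eqref{eq:ward}. Since $du$ is complex linear, \eqref{eq:T} gives
\begin{equation}\label{eq:key}
u(g)(\varphi_0)=u(g_{s_0})(\varphi_{s_0})-\int_0^{s_0}\Big(s^J\,du(g_s)(Dg)(\varphi_s)+u(g_s)\big((\partial_s+iL_X)\varphi_s\big)\Big)\,ds .
\end{equation}

3) Take $\varphi_s=T_s\varphi$ with $\supp\varphi\subset K$. The integrand becomes
\[
s^J\big(du(g_s)(Dg)(T_s\varphi)+u(g_s)(D\varphi)\big).
\]
For fixed $s>0$ this is holomorphic in $g$ near every point of $\cU^+$, and so is the first term of \eqref{eq:key}. By \eqref{eq:cauchy} and \eqref{eq:margin}, the $g$-derivatives of the integrand of order at most $r$ are $O(s^{J-N_{r+1}})$ uniformly on $\cU^+$.

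Take $J\geq N_{r+1}$. By dominated convergence, the right side of \eqref{eq:key} and its derivatives up to order $r$ are continuous on all of $\cU^+$. They are bounded by a multiple of $\|\varphi\|_{C^{k+J+1}}$. This proves that the limits exist. At every admissible metric in $\cU$ the limit is given by the same right side, which is $C^r$ on the real metrics of $\cU$. Since $r$ and $g_0$ are arbitrary, the boundary value is smooth. $\Box$

\subsection{Wavefront Set Estimates}

To multiply boundary values we need convergence in a stronger sense. For each $\cV$, define the closed cone
\begin{equation}\label{eq:Lambda}
\Lambda=\{(x,\xi)\in T^*M^\cV\setminus0:\ \xi(X)\leq0\text{ for every escape field }X\text{ of }g_0\}.
\end{equation}

\begin{proposition}\label{prop:WF}
In theorem \ref{thm:boundary}, $u(g_j)\to u(g_0)$ in $\cD'_\Lambda$ for every sequence $g_j\to g_0$ from the Feynman side.
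\end{proposition}
\textbf{Proof:} Suppose that $\xi^0(X)>0$ at $x^0$ for an escape field $X$. In coordinates near $x^0$ put $\psi=x\cdot\xi$, with $\xi$ close to $\xi^0$. Let $\chi$ be a test function supported so close to $x^0$ that $X\psi\geq2c>0$ on its support. For $\lambda\geq1$ we use \eqref{eq:key} with
\[
\varphi_s=(T_s\chi)\,e^{-i\lambda T_s\psi},\qquad(\partial_s+iL_X)\varphi_s=s^J\big(D\chi-i\lambda(D\psi)T_s\chi\big)e^{-i\lambda T_s\psi}.
\]
After shrinking $s_0$ we have $\Im T_s\psi\leq-cs$ on $\supp\chi$. Hence, for allowable $g\in\cU^+$,
\begin{equation}\label{eq:oscillatory}
|u(g)(\chi e^{-i\lambda\psi})|\leq C\lambda^ke^{-c\lambda s_0}+C\lambda^{k+1}\int_0^{s_0}s^{J-N_1}e^{-c\lambda s}ds\leq C'\lambda^{k+N_1-J}.
\end{equation}
Here $J\geq N_1$ is arbitrary, while $k$ and $N_1$ do not depend on it.

For a given $J$, all but finitely many $g_j$ lie in $\cU^+$. For each remaining one the same estimate holds with its own $s_0$, because $T_sg_j$ stays close to the interior point $g_j$ for small $s$. So the decay is rapid, uniformly in $j$. $\Box$

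\begin{lemma}\label{lem:product}
Let $(x,\xi)\in\Lambda$. If the points $x_v$ all coincide, then $\sum_v\xi_v=0$. If they are distinct, then $\xi(X)<0$ for every escape field $X$.

Furthermore, suppose that $u_j\to u$ in $\cD'_\Lambda$ on an open subset of $M^\cV$ on which $x_v\neq x_{v'}$, and that $w_j\to w$ in $\cD'_\Lambda$ on $M^2$. Then $u_j\cdot w_j(x_v,x_{v'})\to u\cdot w(x_v,x_{v'})$ in $\cD'_\Lambda$ on that subset.
\end{lemma}
\textbf{Proof:} Suppose that $\xi(X)=0$ for one escape field. Since $X\pm Y$ are escape fields for small compactly supported $Y$, we get $\xi(Y)=0$ for all $Y$. This means that $\sum_{v:x_v=p}\xi_v=0$ for each $p\in M$. For distinct points it would force $\xi=0$. For coinciding points the hypothesis holds, because lemma \ref{lem:escape} gives an escape field vanishing there.

For the last claim, the covectors of the first factor satisfy $\xi(X)\leq0$ and those of the second satisfy $\xi(X)<0$. Their sums are therefore non-zero and lie in $\Lambda$. $\Box$

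\section{Feynman Amplitudes of Complex Metrics}\label{sec:complex}

We now show that Euclidean amplitudes are tempered. This is elliptic theory in which one keeps track of the constants. We write $A\preceq B$ if $A\leq C[g]_k^NB$ for some $C,k,N$ independent of $g\in\cA$. The size of $N$ will play no role.

\subsection{Complex Powers with Polynomial Bounds}

Fix $m>0$. For $g\in\cA$ let
\[
Pu=-\mu^{-1}\operatorname{div}(\mu\,g^{-1}du)+m^2u .
\]
By \eqref{eq:coercive}, for $\lambda\geq0$,
\[
\Re\langle\mu(P+\lambda)u,u\rangle\geq\kappa\big(\|du\|^2+(m^2+\lambda)\|u\|^2\big).
\]
So $P+\lambda:H^1\to H^{-1}$ is invertible by the Lax--Milgram lemma. The usual proof of elliptic regularity by difference quotients gives $\|u\|_{H^{r+2}}\preceq\|Pu\|_{H^r}$ for integers $r\geq0$, since each step costs a power of $[g]_k$. As $P$ commutes with its resolvent and has transpose $\mu P\mu^{-1}$, it follows that
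\begin{equation}\label{eq:resolvent}
\|(P+\lambda)^{-1}\|_{H^r\to H^r}\preceq(1+\lambda)^{-1},\qquad r\in2\mathbb Z,\ \lambda\geq0 .
\end{equation}

For $\Re z>-1$ and a positive integer $L>\Re z$, the complex powers are given by
\begin{equation}\label{eq:power}
P^{-1-z}=\frac1{\Gamma(L-z)\Gamma(1+z)}\int_0^\infty\lambda^{L-1-z}(-\partial_\lambda)^L(P+\lambda)^{-1}\,d\lambda .
\end{equation}
Integration by parts shows that this does not depend on $L$ and that it equals $P^{-1}$ at $z=0$. Let $K_z(g)$ be its kernel with respect to the complex volume density of $g$, and let $G(g)=K_0(g)$ be the Green function. These kernels are symmetric and holomorphic in $(g,z)$. They are covariant, since $\Phi_r^*$ preserves $H^1$ and intertwines the operators.

\begin{proposition}\label{prop:kernel}
Let $z$ range over a relatively compact open subset of $\{\Re z>-1\}$, and let $l\in\mathbb N$. The following hold on compact subsets of $M\times M$, uniformly in $z$.
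\begin{itemize}
\item[(a)] Away from the diagonal, $K_z$ is smooth and $\|K_z\|_{C^l}\preceq1$. For $\Re z$ large enough, $K_z$ is $C^l$ everywhere.
\item[(b)] In a chart and for $x\neq y$ there is a finite expansion
\begin{equation}\label{eq:expansion}
\sin(2\pi z)K_z(x,y)=\sum_{j\geq0}|x-y|^{2z+2-n+j}a_j\Big(z;x,y,\frac{x-y}{|x-y|}\Big)+b(z;x,y).
\end{equation}
The functions $a_j$ and $b$ are holomorphic in $(g,z)$ and have $C^l$ norms $\preceq1$.
\item[(c)] Suppose that two allowable metrics $g,g'$, possibly on different manifolds, agree on a common open subset $O$. Then $K_z(g)-K_z(g')$ is smooth on $O\times O$ and holomorphic in $z$.
\end{itemize}
\end{proposition}
\textbf{Proof:} We follow Seeley's construction \cite{Se} to a finite order.

1) Work in a chart, and put $p=g^{-1}(\xi,\xi)$ and $\tau=m^2+\lambda$. By \eqref{eq:coercive},
\begin{equation}\label{eq:elliptic}
|\xi|^2+\theta\preceq|p+\theta|\qquad\text{for all }\theta\geq0 .
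\end{equation}
The parametrix recursion for $P+\lambda$ starts from $r_0=(p+\tau)^{-1}$. It produces symbols $r_j$ which are finite sums of terms
\begin{equation}\label{eq:terms}
q(x)\,\xi^\alpha(p+\tau)^{-\ell},\qquad\ell\geq1,\quad|\alpha|-2\ell=-2-j .
\end{equation}
Here $q$ is a polynomial in $g^{-1}$ and the derivatives of $g$. By \eqref{eq:elliptic},
\[
|\partial_x^\beta\partial_\xi^\gamma\partial_\lambda^\iota r_j|\preceq(|\xi|^2+\tau)^{-1-\iota-(j+|\gamma|)/2}.
\]

Let $\chi_0,\chi_1$ be cutoffs in the chart with $\chi_1=1$ near $\supp\chi_0$, and let $B=\sum_{j<J}\Op(r_j)$. Then
\[
(P+\lambda)\chi_1B\chi_0=\chi_0+S,\qquad S=\chi_1\Op(\rho)\chi_0+[P,\chi_1]B\chi_0,
\]
where $\rho$ is a sum of terms as in \eqref{eq:terms}, now with $|\alpha|-2\ell\leq-J$.

Fix $L$ and an even $r>l+n/2$. For $J$ large, the kernels of $\partial_\lambda^\iota S$ with $\iota\leq L$ are compactly supported and have $C^{2r}$ norms $\preceq(1+\lambda)^{-L-1}$. For the first summand this follows by integrating the symbol bound in $\xi$. For the second one first integrates by parts in $\xi$, using that the supports are disjoint. Now
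\[
(P+\lambda)^{-1}\chi_0=\chi_1B\chi_0-(P+\lambda)^{-1}S .
\]
By \eqref{eq:resolvent}, the last term contributes to \eqref{eq:power} an operator $H^{-r}\to H^r$ of norm $\preceq1$. The integral of each term \eqref{eq:terms} is a Beta integral. We obtain
\begin{equation}\label{eq:symbol}
P^{-1-z}\chi_0=\chi_1\Op(\sigma_z)\chi_0+(\text{a kernel with }C^l\text{ norm}\preceq1).
\end{equation}
Here $\sigma_z$ is a finite sum of terms $c(z)q(x)\xi^\alpha(p+m^2)^{-\ell-z}$, with $c$ holomorphic and with the principal branch of the power. Both summands of \eqref{eq:symbol} are holomorphic in $(g,z)$.

The symbol $\sigma_z$ has order $-2-2\Re z$ and seminorms $\preceq1$, and it depends only on $g$ in the chart. Since $l$ is arbitrary, this proves (a) and (c).

2) Expand $\sigma_z$ for $|\xi|\geq1$ by Taylor's formula in $m^2$, and bound the remainder with \eqref{eq:elliptic}. Up to another $C^l$ kernel of norm $\preceq1$, this replaces $\sigma_z$ by $(1-\chi(\xi))\sum_j\sigma_{z,j}$. Here $\chi$ is a cutoff equal to $1$ near $0$, and $\sigma_{z,j}$ is homogeneous of degree $-2-2z-j$ with derivatives $\preceq1$ on the unit sphere.

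We recall from \cite[section 3.2 and Theorems 7.1.16, 7.1.18]{Ho} that a smooth function on $\R^n\setminus0$, homogeneous of degree $d$, extends to a homogeneous distribution on $\R^n$. The extension is meromorphic in $d$, with at most simple poles at integers. Its inverse Fourier transform is homogeneous of degree $-d-n$ and smooth away from $0$. These operations are linear and continuous in the restriction to the sphere, and do not involve $g$.

The factor $\sin(2\pi z)$ removes the poles. The extensions of the $\sigma_{z,j}$ then give the terms $a_j$. Their products with $\chi$ are compactly supported distributions, whose Fourier transforms are smooth and go into $b$. Dividing by the volume density at $y$ gives (b). $\Box$

\subsection{Meromorphic Continuation and Renormalization}

A Feynman graph $\Gamma$ has a finite vertex set $\cV$ and a finite edge set $\cE$. Loops and multiple edges are allowed. Each end of an edge $e$ carries some number of covariant derivatives of $g$, and $d_e$ denotes their total number. For a symmetric kernel $K$, let $K^e$ be $K$ with these derivatives applied, evaluated at the endpoints of $e$. When all $\Re z_e$ are large, the regularized amplitude of \cite{DZ},
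\[
A_\Gamma(g,z)=\prod_{e\in\cE}K^e_{z_e}(g),
\]
is a continuous tensor on $M^\cV$.

To continue it in $z$ we use the real Fulton--MacPherson space \cite{FM}, \cite[section 5]{AS}. This is a manifold with corners $M[\cV]$ with a proper smooth map to $M^\cV$, which is a diffeomorphism over the configurations of distinct points. Its boundary hypersurfaces are indexed by the subsets $S\subset\cV$ with $|S|\geq2$, and we denote defining functions by $\rho_S$. We need three properties.
\begin{itemize}
\item If $x_v,x_{v'}$ lie in one chart, then $(x_v-x_{v'})/|x_v-x_{v'}|$ lifts to a smooth function, and $|x_v-x_{v'}|$ lifts to a smooth positive multiple of $\prod_{S\ni v,v'}\rho_S$.
\item A smooth density lifts to $\prod_S\rho_S^{n(|S|-1)-1}$ times a smooth density.
\item Fix $v_0\in\cV$. Near the total diagonal of a chart $O$, the space is a product $O\times[0,\rho_0)\times C$ with $C$ a compact manifold with corners. Here $x_v=x_{v_0}+\rho_\cV\theta_v$, where the $\theta_v$ are smooth on $C$ and $\sum|\theta_v|^2=1$. The other $\rho_S$ can be taken to be functions on $C$.
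\end{itemize}

\begin{proposition}\label{prop:mero}
The amplitude $A_\Gamma(g,z)$ continues meromorphically, as a distribution, to $\{\Re z_e>-1\}$. On each relatively compact open set of $z$ there is a product $\ell(z)$ of functions
\begin{equation}\label{eq:poles}
2\sum_{e\in F}z_e-j,\qquad\emptyset\neq F\subset\cE,\quad j\in\mathbb Z,
\end{equation}
independent of $g$, such that $\ell(z)A_\Gamma(g,z)$ is holomorphic in $z$. As a function of $g$, it is covariant and tempered, uniformly in $z$.
\end{proposition}
\textbf{Proof:} Enlarge the set of $z$ so that it is convex and meets the region where all $\Re z_e$ are large. Lift $A_\Gamma(g,z)(\varphi)$ to $M[\cV]$ and localize near a point lying over $x^0\in M^\cV$.

Edges whose endpoints are distinct at $x^0$ give smooth factors, by proposition \ref{prop:kernel}(a). For the other edges we insert \eqref{eq:expansion}. For a loop only $b$ contributes, because the other terms vanish on the diagonal to high order when $\Re z_e$ is large. After multiplication by $\prod_e\sin(2\pi z_e)$, we get a finite sum of integrals
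\begin{equation}\label{eq:integrals}
\int\prod_S\rho_S^{\gamma_S(z)-1}B(z;\rho,y)\,\varphi\,d\rho\,dy,\qquad\gamma_S(z)=n(|S|-1)+\sum_{e\in F,\ e\subset S}(2z_e+2-n-d_e).
\end{equation}
Here $(\rho,y)$ are local coordinates, $F$ is the set of edges for which a singular term was chosen, and $e\subset S$ means that both endpoints lie in $S$. The function $B$ is compactly supported and holomorphic in $(g,z)$. It satisfies $\|B\|_{C^l}\preceq1$, with $l$ as large as we like.

If no edge of $F$ lies in $S$, then $\gamma_S>0$. Otherwise we integrate by parts in $\rho_S$ until the exponent has positive real part for all $z$ considered. The number of steps does not depend on $g$, and each step divides by a function \eqref{eq:poles}. This gives the continuation and the bound $|\ell(z)A_\Gamma(g,z)(\varphi)|\preceq\|\varphi\|_{C^l}$. Covariance holds for large $\Re z_e$, and hence everywhere by uniqueness of the continuation. $\Box$

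\medskip
We remove the poles with Speer's evaluator \cite{Sp}. Order the edges as $e_1,\dots,e_p$, and choose positive radii with $r_j\leq r_{j+1}/3$ and $r_p\leq1/4$. The torus $|z_{e_j}|=r_j$ misses the zeros of the functions \eqref{eq:poles}. The set of such radii is convex, so the mean over the torus of a function with only these poles does not depend on them. Let $\operatorname{ev}$ denote this mean, averaged over all orderings.

The map $\operatorname{ev}$ is multiplicative on functions of disjoint sets of variables, because a random ordering induces independent random orderings on disjoint sets. On a function holomorphic in the polydisc it is evaluation at $0$.

\begin{definition}
The renormalized amplitude of $g\in\cA$ is $R_\Gamma(g)=\operatorname{ev}A_\Gamma(g,\cdot)$.
\end{definition}

We need some notation to state its properties. For $I\subset\cV$, let $\Gamma_I$ be the induced subgraph and $\partial I$ the set of edges joining $I$ to $I^c$. Let $M_I\subset M^\cV$ be the open set where $x_v\neq x_{v'}$ for all $v\in I$ and $v'\notin I$. The graph $\Gamma\setminus F$ has the same vertices as $\Gamma$, with the edges in $F$ deleted. Finally, for a chart $O$ and $\varphi\in C_c^\infty(O\times\R^{n(|\cV|-1)})$, we set for small $\epsilon$, componentwise,
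\[
\varphi_\epsilon(x)=\varphi\Big(x_{v_0},\Big(\frac{x_v-x_{v_0}}\epsilon\Big)_{v\neq v_0}\Big),\qquad\omega_\Gamma=\sum_{e\text{ not a loop}}(n-2+d_e).
\]

\begin{proposition}\label{prop:euclid}
The family $R_\Gamma$ is tempered and covariant. For $\emptyset\neq I\subsetneq\cV$,
\begin{equation}\label{eq:factor}
R_\Gamma=(R_{\Gamma_I}\otimes R_{\Gamma_{I^c}})\prod_{e\in\partial I}G^e\qquad\text{on }M_I .
\end{equation}
For $\eta>0$ and $\varphi$ supported in a fixed compact set, there is a $k$ such that
\begin{equation}\label{eq:scaling}
|R_\Gamma(g)(\varphi_\epsilon)|\preceq\epsilon^{n(|\cV|-1)-\omega_\Gamma-\eta}\|\varphi\|_{C^k}.
\end{equation}
If $g$ and $g'$ agree on $O$, then $W=G(g)-G(g')$ is smooth on $O\times O$ and
\begin{equation}\label{eq:local}
R_\Gamma(g)=\sum_{F\subset\cE}R_{\Gamma\setminus F}(g')\prod_{e\in F}W^e\qquad\text{on }O^\cV .
\end{equation}
\end{proposition}
\textbf{Proof:} The first claim follows from proposition \ref{prop:mero}. The analogues of \eqref{eq:factor} and \eqref{eq:local}, with $A$ and $K_{z_e}$ in place of $R$ and $G$, hold pointwise for large $\Re z_e$. By proposition \ref{prop:kernel}(a) and (c), the factors indexed by $\partial I$ and by $F$ are smooth and holomorphic for $\Re z_e>-1$. So both identities continue meromorphically, and we apply $\operatorname{ev}$.

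For \eqref{eq:scaling} we may assume $|\cV|\geq2$ and use the product structure near the total diagonal. There $\varphi_\epsilon$ lifts to $\varphi(x_{v_0},\rho_\cV\theta/\epsilon)$. The substitution $\rho_\cV=\epsilon\rho'$ turns \eqref{eq:integrals} into $\epsilon^{\gamma_\cV(z)}$ times an integral of the same form, with bounded support and with bounds uniform in $\epsilon$. On small enough tori we have $\Re\gamma_\cV\geq n(|\cV|-1)-\omega_\Gamma-\eta$, since $n-2+d_e\geq0$. $\Box$

\section{Wick Rotation}\label{sec:wick}

By sections \ref{sec:boundary} and \ref{sec:complex}, the Green function and the amplitudes have Lorentzian boundary values. It remains to identify them.

\subsection{The Feynman Propagator}

We write $(x,\xi)\sim(y,\xi')$ if the two covectors lie on the same null bicharacteristic of $g_0$.

\begin{theorem}\label{thm:propagator}
Let $g_0$ be admissible. As $g\to g_0$ from the Feynman side, $G(g)$ converges to a symmetric distribution $G$ with the following properties.
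\begin{itemize}
\item[(a)] $P_xG=-i\delta$, where $P=-\Box_{g_0}+m^2$ and $\delta$ is the kernel of the identity for the Lorentzian volume density.
\item[(b)] $G$ has the Feynman wavefront set:
\begin{equation}\label{eq:feynman}
WF(G)\subset\{(x,\xi;x,-\xi)\}\cup\{(x,\xi;y,-\xi'):(x,\xi)\sim(y,\xi'),\ (t(x)-t(y))\,\xi(V)<0\}.
\end{equation}
\item[(c)] Let $u=G\varphi$ for a test function $\varphi$ on $M$. For $\omega>0$, $\chi\in C_c^\infty(\R\setminus0)$ and $\phi\in C_c^\infty(\Sigma)$,
\[
\int_Mu\,\chi(t/\lambda)\,\phi\,e^{-i\omega|t|}\,dt\,d\mathrm{vol}_h=O(\lambda^{-\infty})\qquad\text{as }\lambda\to\infty .
\]
\end{itemize}
\end{theorem}
\textbf{Remark:} Part (c) says that $u$ contains no modes $e^{+i\omega|t|}$ at $t=\pm\infty$. If $\Sigma$ is compact and $g_0$ is ultra-static for large $|t|$, testing against the spatial eigenfunctions shows that $G$ is the usual in-out propagator.

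\medskip
\noindent\textbf{Proof:} The family $G(g)$ is covariant, and it is tempered by \eqref{eq:resolvent}. So theorem \ref{thm:boundary} and proposition \ref{prop:WF} apply. Part (a) is the limit of the equation for $G(g)$, because $\mu\to i|\mu|$.

For (b), let $(x,\xi;y,-\xi')\in WF(G)\subset\Lambda$. If $x=y$, then $\xi=\xi'$ by lemma \ref{lem:product}. If $x\neq y$, we apply that lemma to the escape field $fV$ with $f(t(y))=0$ and get
\begin{equation}\label{eq:sign}
(t(x)-t(y))\,\xi(V)<0 .
\end{equation}
In particular $\xi\neq0$. Off the diagonal $P_xG=0$, so $\xi$ is null. By propagation of singularities \cite[Theorem 6.1.1]{DH}, we stay in $WF(G)$ when we move $(x,\xi)$ along its bicharacteristic with $(y,\xi')$ fixed, as long as $x\neq y$. Move it until it reaches the Cauchy surface $t=t(y)$. The endpoint lies in the closed set $WF(G)$ and violates \eqref{eq:sign}. It must therefore lie over the diagonal, so it is $(y,\xi';y,-\xi')$. This proves (b).

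For (c) we repeat the proof of proposition \ref{prop:WF}, using the bound
\[
|G(g)(\varphi^1\otimes\varphi^2)|\preceq\|\varphi^1\|_{L^2}\|\varphi^2\|_{L^2}.
\]
This bound and the corresponding one for $dG$ need no restriction on supports. Let $X=fV$, $\psi=\omega|t|/\lambda$ and $\chi_\lambda=\chi(t/\lambda)\phi\,dt\,d\mathrm{vol}_h$. For large $\lambda$ we have $X=(a_\pm t+b_\pm)\partial_t$ on $\supp\chi_\lambda$, with $a_\pm>0$. There $X\psi\geq2c>0$, and all $L_X^j\psi$ and $L_X^j\chi_\lambda$ are bounded uniformly in $\lambda$. Insert
\[
\varphi_s=(T_s\chi_\lambda)e^{-i\lambda T_s\psi}\otimes T_s\varphi
\]
in \eqref{eq:key}. The support of $\chi_\lambda$ has volume $O(\lambda)$, so as in \eqref{eq:oscillatory} we get the bound $C\lambda^{1/2+N_1-J}$, uniformly for allowable $g\in\cU^+$. Let $g\to g_0$. Since $J$ is arbitrary, (c) follows. $\Box$

\subsection{Renormalized Amplitudes}

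\begin{theorem}\label{thm:main}
Let $g_0$ be admissible, $m>0$, and $\Gamma$ any Feynman graph. As $g\to g_0$ from the Feynman side, $R_\Gamma(g)$ converges with all its $g$-derivatives. The limit $R_\Gamma(g_0)$ depends smoothly on $g_0$ and has the following properties.
\begin{itemize}
\item[(a)] (Microlocal condition) Along sequences the convergence holds in $\cD'_\Lambda$. Over the total diagonal, $WF(R_\Gamma(g_0))$ is conormal to that diagonal.
\item[(b)] (Factorization) The identity \eqref{eq:factor} holds at $g_0$, with $G$ the Feynman propagator of theorem \ref{thm:propagator}. In particular, if $\Gamma$ has no edge from a vertex to itself, $R_\Gamma(g_0)$ equals $\prod_eG^e$ on configurations of distinct points.
\item[(c)] (Power counting) $R_\Gamma(g_0)(\varphi_\epsilon)=O(\epsilon^{n(|\cV|-1)-\omega_\Gamma-\eta})$ for every $\eta>0$.
\item[(d)] (Regularization) The amplitudes $A_\Gamma(g,z)$ converge, away from the zeros of the functions \eqref{eq:poles}, to a family $A_\Gamma(g_0,z)$ which is meromorphic on $\{\Re z_e>-1\}$. On configurations of distinct points it is the product of the boundary values of the $K^e_{z_e}$. Moreover $R_\Gamma(g_0)=\operatorname{ev}A_\Gamma(g_0,\cdot)$.
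\end{itemize}
In particular, for the metrics \eqref{eq:lapse} the function $w\mapsto R_\Gamma(g_w)$ is holomorphic for $\Re w>0$, is the Riemannian amplitude for $w>0$, and tends to $R_\Gamma(g_0)$ as $w\to i$.
\end{theorem}
\textbf{Proof:} By proposition \ref{prop:euclid}, theorem \ref{thm:boundary} applies to $R_\Gamma$. This gives convergence and smoothness. Part (a) follows from proposition \ref{prop:WF} and lemma \ref{lem:product}.

For (b), take a sequence $g_j\to g_0$. The tensor product $R_{\Gamma_I}(g_j)\otimes R_{\Gamma_{I^c}}(g_j)$ converges in $\cD'_\Lambda$, because the condition $\xi(X)\leq0$ is additive. Each $G^e$ is a tempered covariant family, so it converges in $\cD'_\Lambda$ on $M^2$. For $e\in\partial I$ its two arguments are distinct on $M_I$. Applying lemma \ref{lem:product} once for each such edge, we may pass to the limit in \eqref{eq:factor}.

For (c), use the variables $x=x_{v_0}$ and $y_v=(x_v-x)/\epsilon$. In these variables the diagonal action of $X$ is
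\[
X(x)\cdot\partial_x+\sum_{v\neq v_0}\frac{X(x+\epsilon y_v)-X(x)}\epsilon\cdot\partial_{y_v}.
\]
Its coefficients are bounded with all derivatives on $\supp\varphi$, uniformly in $\epsilon$. So are the zeroth order terms of $L_X$. Hence $T_s\varphi_\epsilon$ and $D\varphi_\epsilon$ are again of the form $\tilde\varphi_\epsilon$, with $\tilde\varphi$ supported in $\supp\varphi$ and bounded in $C^\infty$. By Cauchy's estimate, \eqref{eq:scaling} also holds for $dR_\Gamma$, with a larger power of $[g]_k$. For $J$ larger than that power, \eqref{eq:key} gives the bound of (c) uniformly for allowable $g\in\cU^+$, and hence at $g_0$.

For (d), we apply theorem \ref{thm:boundary} to $\ell(z)A_\Gamma(g,z)$. By proposition \ref{prop:mero} the bounds in its proof are uniform in $z$. By Vitali's theorem the convergence is locally uniform in $z$ and the limit is holomorphic. In particular the limit commutes with the torus means which define $\operatorname{ev}$. The product formula follows as in (b).

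The last statement follows from the example \eqref{eq:gw}. $\Box$

\medskip
\noindent\textbf{Remarks:} Properties (b) and (c) are the Epstein--Glaser conditions in their form for graphs \cite{EG,BF,NST}. The sets $M_I$ cover the complement of the total diagonal, so (b) determines $R_\Gamma$ there from smaller graphs. Then (c) says that the extension to the diagonal has scaling degree at most $\omega_\Gamma$.

Consider an interaction which is polynomial in the field and its covariant derivatives, with compactly supported smooth coefficients. Each coefficient of the perturbation series of a smeared correlation function is a finite sum of terms $R_\Gamma(g)(\varphi)$, where $\varphi$ depends on $g$ only through $\mu$ and $g^{-1}$. So the whole renormalized Euclidean series continues, term by term, to a renormalized Lorentzian one. Graphs with one vertex give the in-out expectation values of Wick polynomials, such as the stress tensor. For these $\Lambda$ is empty, and the convergence is in $C^\infty$.

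\subsection{Locality and General Globally Hyperbolic Spacetimes}\label{sub:local}

The complex powers depend on the metric everywhere. We now show that distant geometry enters the renormalized amplitudes only through the smooth part of the propagator. This is the form which local covariance \cite{HW} takes for graphs.

\begin{proposition}\label{prop:local}
Let $(M,g_0)$ and $(M',g_0')$ be admissible, and suppose that an isometry identifies a neighborhood of $p\in M$ with an open subset of $M'$. Then $W=G(g_0)-G(g_0')$ is smooth near $(p,p)$, and \eqref{eq:local} holds for $g_0,g_0'$ near $(p,\dots,p)$.
\end{proposition}
\textbf{Proof:} Each half of the timelike cone is convex, so we can choose the one-forms $\nu,\nu'$ in \eqref{eq:gw} to agree near $p$. Then $g_w=g_w'$ near $p$, and \eqref{eq:local} holds for these metrics. It is enough to show that $W_w=G(g_w)-G(g'_w)$ converges in $C^\infty$ near $(p,p)$ along a sequence $w\to i$.

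1) We construct a common escape field near $p$. By lemma \ref{lem:escape} there are escape fields $X$ on $M$ and $X'$ on $M'$ which vanish at $p$. Let $\theta$ be a cutoff supported in the common neighborhood, with $0\leq\theta\leq1$ and $\theta=1$ near $p$. Taking $\theta$ to be a slowly varying function of $\log|x-p|$, we can make $|x-p||d\theta|$ as small as we like. For $X''=\theta X+(1-\theta)X'$ we have
\[
L_{X''}g_0'=\theta L_Xg_0+(1-\theta)L_{X'}g_0'+O(|x-p||d\theta|).
\]
So $X''$ is an escape field on $M'$. Let $O$ be a neighborhood of $p$ on which $X''=X$ and $g_w=g_w'$.

2) Let $\chi\in C_c^\infty(O)$ equal $1$ near $p$, and let $P_w$ be the operator of $g_w$. For $y$ near $p$, regard $\chi\,G(g_w')(\cdot,y)$ as a compactly supported distribution on $M$, and apply $P_w$ and then $P_w^{-1}$. For $x,y$ near $p$ this gives
\[
W_w(x,y)=-\int G(g_w)(x,q)\,\big([P_w,\chi]G(g_w')\big)(q,y)\,d\mathrm{vol}_{g_w}(q).
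\]
Here $q\in\supp d\chi$ is distinct from $x$ and $y$. By proposition \ref{prop:WF} and lemma \ref{lem:product}, each factor converges in $\cD'_{\Lambda'}$ for a closed cone $\Lambda'$ on which the pairing with $X$ is strictly negative. The same is then true of the product, and of its integral in $q$.

Since $X(p)=0$, such a cone has no point over $(p,p)$. Being closed, it has none over a neighborhood of $(p,p)$. The convergence there is therefore in $C^\infty$. $\Box$

\medskip
Now let $(N,g)$ be any smooth globally hyperbolic spacetime. By a Feynman parametrix we mean a symmetric distribution $H$ on $N\times N$ such that $P_xH+i\delta$ is smooth and \eqref{eq:feynman} holds for $H$. In \eqref{eq:feynman}, $t$ is now any time function and $V$ any future timelike vector field.

\begin{corollary}
For every Feynman parametrix $H$ on $(N,g)$ there is a unique family of distributions $R^H_\Gamma$ on $N^\cV$ with the following two properties.
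\begin{itemize}
\item It satisfies \eqref{eq:factor} with $H$ in place of $G$.
\item Whenever a neighborhood of $p\in N$ is identified isometrically with an open subset of an admissible $(M,g_0)$, we have near $(p,\dots,p)$
\begin{equation}\label{eq:glue}
R^H_\Gamma=\sum_{F\subset\cE}R_{\Gamma\setminus F}(g_0)\prod_{e\in F}\big(H-G(g_0)\big)^e .
\end{equation}
\end{itemize}
\end{corollary}
\textbf{Proof:} Every $p$ has such a neighborhood: in normal coordinates, glue $g$ to the Minkowski metric outside a small ball. Uniqueness follows by induction on $|\cV|$.

1) We check that \eqref{eq:glue} defines a germ at $(p,\dots,p)$. Restrict to a neighborhood of $p$ which is causally convex in both spacetimes. There $H-G(g_0)$ satisfies \eqref{eq:feynman}, and $P_x(H-G(g_0))$ is smooth. Any singularity would propagate in $x$ both to the past and to the future of $y$, which \eqref{eq:feynman} forbids. So $H-G(g_0)$ is smooth there. By proposition \ref{prop:local} and the binomial expansion, the germ does not depend on the choice of $(M,g_0)$.

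2) Given $x\in N^\cV$, group the vertices into clusters according to their position. Near $x$, define $R^H_\Gamma$ as the tensor product of the germs \eqref{eq:glue} of the clusters, multiplied by $H^e$ for each edge between different clusters.

This product exists. By theorem \ref{thm:main}(a), a covector over $x$ coming from the first factor has sum zero in each cluster. Suppose that some of the connecting edges contribute non-zero covectors, and consider a latest cluster among their endpoints. By \eqref{eq:feynman}, their covectors at this cluster all satisfy $\xi(V)<0$. So the total covector is not zero.

3) At a configuration $x'$ near $x$, the clusters refine those of $x$. By theorem \ref{thm:main}(b) and the identity $G+(H-G)=H$, each germ \eqref{eq:glue} factorizes over the finer clusters, with $H$ on the connecting edges. So the local definitions agree on overlaps and define a distribution on $N^\cV$. Over $N_I$, each cluster lies in $I$ or in $I^c$, and regrouping the factors gives \eqref{eq:factor}. $\Box$

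\medskip
\noindent\textbf{Remark:} If $H$ is the time-ordered two-point function of a Hadamard state, then $H(x,y)$ equals the two-point function whenever $x$ is not in the causal past of $y$. The identity \eqref{eq:factor} then contains the usual causal factorization of time-ordered products.

\end{document}
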